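\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\pd}{\operatorname{pd}}
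\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\mN}{m_{\mathrm N}}

\title{The period dimension of global $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of parameters on which an overconvergent $F$-isocrystal over a finite field really depends, provided that its monodromy is simple and its level is greater than $1$. The bound is read off from the generic slopes. It is a characteristic $p$ counterpart of Khelifa's bound for global variations of Hodge structures. For a generically ordinary smooth projective family with full symplectic or orthogonal monodromy, not of abelian or K3 type, it says that the $\ell$-adic cohomology comes from a base of dimension at most the smallest interior Hodge number. Calabi--Yau hypersurfaces of every dimension at least $3$ attain the bound.
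\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
Let $S$ be a smooth irreducible variety carrying a family of motives. Over $\mathbb C$, the number of parameters that the family really uses is the dimension of its period image. Griffiths transversality bounds this number by a quadratic function of the Hodge numbers \cite{CKT}. Khelifa \cite{Kh} found that a Hodge generic variation of level at least $3$ on an algebraic base is much more constrained than a germ: for period domains, his bound is linear in the Hodge numbers. His proof rests on the distribution of Hodge loci \cite{BKU}.

We study the same problem over $k=\overline{\F}_p$. There is now no period domain and no integral lattice. Unless the family comes with a moduli space, such as a Shimura variety, we know of no earlier bound of any size. The known trace of transversality is the theorem of Drinfeld and Kedlaya \cite{DK}: consecutive generic slopes of an indecomposable $F$-isocrystal differ by at most $1$.

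From now on $S$ is a smooth irreducible $k$-variety. A \emph{global $F$-isocrystal} on $S$ is an overconvergent $F$-isocrystal $\cM$, for the $p$-power Frobenius, which is defined together with $S$ over a finite field. Its \emph{monodromy group} $G$ at $x\in S(k)$ is the Tannaka group of the underlying overconvergent isocrystal. A \emph{fibration of $S$} is a diagram $S\leftarrow S'\rightarrow B$ of smooth irreducible $k$-varieties, where the left arrow is dominant and generically finite, and the right arrow is smooth and surjective with geometrically connected fibres.

\begin{definition}
The \emph{period dimension} $\pd(\cM)$ is the least value of $\dim B$ among the fibrations of $S$ such that $\cM$ has finite monodromy on every closed fibre of $S'\to B$.
\end{definition}

For a polarized integral variation of Hodge structures, this definition gives the dimension of the period image. For a lisse $\ell$-adic sheaf, it gives the least dimension of a variety from which the sheaf is pulled back after a generically finite base change (Remark~\ref{pullback}).

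\begin{question}\label{mainq}
Let $\cM$ be a global $F$-isocrystal.
\begin{itemize}
\item Do the monodromy group and the generic slopes of $\cM$ bound $\pd(\cM)$? For ordinary families, is there a bound linear in the Hodge numbers?
\item Is the bound reached by families of varieties?
\end{itemize}
\end{question}

The Lie algebra $\g\subset\End(\cM_x)$ of $G$ is stable under Frobenius. We take $x$ general. Then $\g$, with its Frobenius, is independent of $x$ up to isomorphism (see \S\ref{cocycle}). We write $\g=\bigoplus_{\lambda\in\Q}\g_\lambda$ for its slope decomposition, and put $\n=\g_{<0}$.

\begin{definition}
We say that $\cM$ has \emph{simple monodromy} if $\g$ is non-zero and semisimple, and its only Frobenius-stable ideals are $0$ and $\g$. The \emph{level} of $\cM$ is then the largest $\lambda$ such that $\g_\lambda\neq0$, or equivalently $\g_{-\lambda}\ne0$.
\end{definition}

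The first condition replaces the $\Q$-simplicity assumed in \cite{Kh}. The level is a rational number. It is at most $1$ for families of abelian varieties or K3 surfaces.

\subsection{Bounds in higher level}
For a vector space with Frobenius $D=\bigoplus D_\lambda$, put
\[
\delta(D)=\sum_{0<\lambda\leqslant1}\lambda\dim D_{-\lambda}.
\]

\begin{definition}
The \emph{Newton bound} is $\mN(\g)=\inf_\h\delta(\n/\h)$, where $\h$ runs over the Frobenius-stable Lie subalgebras of $\n$ which do not contain $\g_{<-1}$.
\end{definition}

In level greater than $1$ we may take $\h=0$, so that $\mN(\g)\leqslant\frac12\dim\g$. Our main result is the following.

\begin{theorem}\label{main}
Let $\cM$ be a global $F$-isocrystal with simple monodromy and level greater than $1$. Then
\[
\pd(\cM)\leqslant\mN(\g).
\]
\end{theorem}

There is no hypothesis on $p$, on ramification at infinity, or on the existence of a lift to characteristic $0$. Since $\pd(\cM)\geqslant1$, the theorem forces $\n$ to be generated by its part of slopes in $[-1,0)$. That is the Drinfeld--Kedlaya restriction, so Theorem~\ref{main} is a form of it which improves with the number of parameters.

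For classical groups the bound can be read off from the Newton polygon.

\begin{theorem}\label{classical}
Let $\cM$ be a global $F$-isocrystal of rank $r$. Assume that $\g$ is absolutely simple and equal to $\mathfrak{sl}_r$, $\mathfrak{sp}_r$ or $\mathfrak{so}_r$. Let $m_a$ be the multiplicity of $a$ as a generic slope of $\cM$.
\begin{itemize}
\item[$(a)$] Let $b$ be a generic slope, with denominator $n$, such that $\sum_{a<b-1}m_a\geqslant1$. If $\g=\mathfrak{so}_r$ and $b$ is the largest slope, assume that this sum is at least $2$. Then
\[
\pd(\cM)\leqslant n\sum_{b-1\leqslant a<b}(b-a)\,m_a .
\]
\item[$(b)$] Assume that the generic slopes are integers, the smallest being $0$ and the largest $w\geqslant2$. Exclude the K3 type, where $\g=\mathfrak{so}_r$, $w=2$ and $m_0=1$. Then
\[
\pd(\cM)\leqslant\min_{0<i<w}m_i .
\]
\end{itemize}
\end{theorem}

The crystalline cohomology of a smooth projective family over $S$ is a global $F$-isocrystal \cite{Amb}, and it is a companion of the $\ell$-adic cohomology \cite{KM}. If the generic fibre is ordinary, the $m_i$ are its Hodge numbers. The number in $(b)$ is then never larger than the bounds for complex period domains stated in \cite{Kh}, and $(b)$ also covers weight $2$.

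Using Kedlaya's construction of crystalline companions \cite{KeII}, which is needed nowhere else, we get a statement about arbitrary $\ell$-adic sheaves. It is in the spirit of the rank $2$ dichotomy of Corlette and Simpson \cite{CS}, whose analogue over finite fields is studied in \cite{KP}.

\begin{corollary}\label{ladic}
Let $\cL$ be a lisse $\overline{\Q}_\ell$-sheaf, $\ell\ne p$, on a smooth geometrically connected variety over $\F_q$. Assume that its geometric monodromy group has simple Lie algebra. Let $\ad\cL\subset\End(\cL)$ be the corresponding sheaf of Lie algebras, and let $E$ be the number field generated by the coefficients of its Frobenius polynomials. Then one of the following holds.
\begin{itemize}
\item[$(i)$] For every closed point $x$, with residue field of order $q_x$, and every Frobenius eigenvalue $\alpha$ of $\ad\cL$ at $x$, the number $q_x\alpha$ is an algebraic integer.
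\item[$(ii)$] After a dominant generically finite base change over $k$, the sheaf $\cL$ is pulled back from a variety of dimension at most $\frac12[E:\Q]\operatorname{rank}(\ad\cL)$.
\end{itemize}
\end{corollary}

Condition $(i)$ is the one satisfied by sheaves which come from abelian schemes.

Here is the idea of the proof of Theorem~\ref{main}. Near the generic point there is a formal period map with values in the unipotent group $N$ of $\n$. We compose it with the projection to $N/H$, where $H$ is the group of $\h$. The fibres of the composite have codimension at most $\delta(\n/\h)$, because transversality makes the equations of slope less than $-1$ automatic. These unexpectedly large fibres play the role of the Hodge loci in \cite{Kh}. We show that they lie in the fibres of an algebraic fibration along which the monodromy drops.

Several ingredients are borrowed. The formal groups attached to Frobenius-stable subalgebras of $\n$ appear in the work of Chai--Oort and D'Addezio--van Hoften on central leaves; see \cite{DvH}. Describing a crystal by descent from the perfection is Drinfeld's point of view \cite{Dr}. Lemma~\ref{transv} adapts the argument of \cite{DK}; see also \cite{KrM}. Taking the coefficients of a relation as first integrals is the method of Ax \cite{Ax}, developed for connections in \cite{BCFN} and in characteristic $p$ in \cite{Ko}. The global input is D'Addezio's parabolicity theorem \cite{DA23} and its local form \cite{DvH}. The new steps are Propositions~\ref{kernel}, \ref{derived} and~\ref{local}.

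\subsection{Sharpness}
Let $U_n$ be the space of smooth hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}_k$. Let $\cM_n$ be their primitive middle crystalline cohomology, and $\g_{(n)}$ its monodromy Lie algebra.

\begin{proposition}\label{sharp}
For $p$ odd and $n\geqslant3$,
\[
\pd(\cM_n)=\mN(\g_{(n)})=h^{n-1,1}=\binom{2n+3}{n+1}-(n+2)^2 .
\]
No global $F$-isocrystal with the same monodromy group and generic slopes as $\cM_n$ has larger period dimension.
\end{proposition}

For $n=4$ this is the number $426$ found over $\mathbb C$ in \cite{Kh}. Thus both parts of Question~\ref{mainq} have a positive answer for simple monodromy in level greater than $1$. We prove no bound in level at most $1$, and we do not know whether the factor $[E:\Q]$ in Corollary~\ref{ladic} is necessary.

\subsection{Notations}
\begin{itemize}
\item \emph{Frobenius modules.} For a perfect field $A$ put $K_A=W(A)[1/p]$, and put $K=K_k$. A \emph{$\ph$-module} is a finite-dimensional $K$-vector space with a bijective semilinear Frobenius $\ph$. By Dieudonn\'e--Manin, their category is semisimple, and it does not change if $k$ is replaced by an algebraically closed extension. \emph{Stable} means stable under $\ph$.
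\item \emph{Groups.} The unipotent $K$-groups with Lie algebras $\n,\h,\dots$ are denoted $N,H,\dots$.
\item \emph{Series.} For a perfect ring $A$ and a finite set of variables $\e=(\e_i)$, the ring $A[[\e^{1/p^\infty}]]$ is the $(\e)$-adic completion of $A[\e^{1/p^\infty}]$. The ideal generated by the $\e_i^{p^n}$ is written $(\e^{p^n})$.
\end{itemize}

\section{Fibres of the formal period map and their first integrals}\label{sec2}

In this section and the next, $\cM$ is a global $F$-isocrystal on $S$ with simple monodromy. Let $\Omega$ be an algebraic closure of $k(S)$, and $L\subset\Omega$ the separable closure of $k(S)$.

\subsection{Close pairs}
A \emph{test ring} is a perfect $k$-algebra $R$ which is complete and separated for the adic topology of a finitely generated ideal. Ideals of definition are always finitely generated. For a $\ph$-module $D$ and an ideal of definition $I$, put
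\[
\widetilde D(R)=\big(D\otimes_KB^+_\cris(R/I)\big)^{\ph=1}.
\]
This does not depend on $I$. Indeed, the Frobenius of $R/I$ acts bijectively on the right-hand side, and for $I\subset I'$ the map $R/I\to R/I'$ has an inverse up to a power of Frobenius. For a stable subgroup $H\subset N$ we define in the same way $\widetilde H(R)=H(B^+_\cris(R/I))^{\ph=1}$.

If the slopes of $D$ lie in $[-1,0)$, then $\widetilde D$ is the universal cover of a connected $p$-divisible group of dimension $\delta=\delta(D)$. It is represented by $k[[x_1^{1/p^\infty},\dots,x_\delta^{1/p^\infty}]]$; see \cite[Prop.~3.1.3, Thm.~4.1.4]{SW}. So an element of $\widetilde D(R)$ has $\delta$ \emph{coordinates}, which are topologically nilpotent elements of $R$.

Let $F$ be a field with $L\subset F\subset\Omega$. It is separably closed, its perfection is $\Omega$, and it has a finite $p$-basis $z_1,\dots,z_e$. Put $e(F)=e$. The \emph{field of constants} $\kappa(F)=\bigcap_nF^{p^n}$ is algebraically closed. A $p$-basis is algebraically independent over $\kappa(F)$, so
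\begin{equation}\label{trdeg}
\trdeg_k\kappa(F)\leqslant\dim S-e(F)=e(L)-e(F).
\end{equation}

\begin{definition}
Two $k$-homomorphisms $a,b\colon\Omega\to R$ to a test ring are \emph{$F$-close}, written $a\sim_Fb$, if they agree on $F$ modulo some ideal of definition.
\end{definition}

This is an equivalence relation, to be thought of as a formal foliation with leaves of dimension $e(F)$. It holds if and only if, modulo each ideal of definition, $a$ and $b$ agree on $F^{p^n}$ for some $n$. Hence the universal $F$-close pair $(s,t)$ consists of the two maps from $\Omega$ to
\[
P_F=\varprojlim_n\ \Omega\otimes_{F^{p^n}}\Omega=\Omega[[\e^{1/p^\infty}]],\qquad\e_i=t(z_i)-s(z_i).
\]
Here $P_F$ is an $\Omega$-algebra through $s$, and $P_F/(\e^{p^n})=\Omega\otimes_{F^{p^n}}\Omega$. The map $t$ sends $F$ into $\Omega[[\e]]$. The constants are the elements on which $s=t$, so $\kappa(F)$ depends only on the relation $\sim_F$.

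Put $B_F=B^+_\cris(P_F/(\e))$. Its elements are the series
\[
\sum_{\alpha\in\Z[1/p]_{\geqslant0}^e}w_\alpha[\e]^\alpha,\qquad w_\alpha\in K_\Omega,\quad\lfloor\alpha\rfloor!\,w_\alpha\to0,
\]
and $\ph(w[\e]^\alpha)=\ph(w)[\e]^{p\alpha}$. We call such a series \emph{bounded} if its coefficients are. Elements of $W(P_F)[1/p]$ are bounded. The bounded series with integral exponents form the subring $W(\Omega)[[\e]][1/p]$.

\subsection{The period cocycle}\label{cocycle}
The adjoint representation of $G$ defines a global $F$-isocrystal in Lie algebras $\cG\subset\End(\cM)$. Let $U\subset S$ be a dense affine open set on which $\cM$ and $\cG$ have constant Newton polygons. On $U$, the convergent $F$-isocrystal underlying $\cG$ has an increasing slope filtration \cite[Cor.~4.2]{Ke}. Its graded pieces are isoclinic, so they become constant on the universal pro-finite-\'etale cover $\widetilde U$ \cite{Cr}. We fix an identification
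\[
\operatorname{gr}\cG|_{\widetilde U}=\g\otimes\cO
\]
of Lie algebras with Frobenius. In particular $\cG_x\cong\g$ for all $x\in U(k)$. We regard $\cO(\widetilde U)$ as a subring of $L$.

Let $A$ be a $p$-adic divided power thickening of an $\cO(\widetilde U)$-algebra. A \emph{frame} over $A$ is an isomorphism of filtered Lie algebras $\g\otimes A[1/p]\to\cG(A)$ which induces the above identification. Frames exist: lift the grading element of $\g$ to the step of index $0$ of the filtration, and decompose $\cG(A)$ into its eigenspaces. Since $\g$ is semisimple, two frames differ by an element of $N(A[1/p])$. In a frame, the connection is $d+\omega$ with $\omega$ an $\n$-valued form.

Over $W(\Omega)$, the slope decomposition gives a frame $\beta$ which commutes with Frobenius. If $a,b\colon\Omega\to R$ agree on $L$ modulo $I$, then $a^*\beta$ and $b^*\beta$ are two such frames over $A_\cris(R/I)$. We define
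\[
c(a,b)=(a^*\beta)^{-1}\circ b^*\beta\in\widetilde N(R).
\]
This is functorial in $R$, and $c(a,b)c(b,b')=c(a,b')$.

\begin{definition}
The \emph{monodromy along $F$} is the smallest stable subgroup $N_F\subset N$ such that $c(s,t)\in\widetilde N_F(P_F)$. Its Lie algebra is $\n_F$.
\end{definition}

Thus $c(a,b)\in\widetilde N_F(R)$ whenever $a\sim_Fb$.

To compute $c(s,t)$, pull $\cG$ back along $t\colon\cO(\widetilde U)\to\Omega[[\e]]$ and choose a frame over $W(\Omega)[[\e]]$. In this frame $t^*\beta$ is an element $g\in N(W(P_F)[1/p])$. The frame $s^*\beta$ is already defined over the divided power envelope of $(\e)$ in $W(\Omega)[[\e]]$, and it is horizontal there because it comes from $W(\Omega)$. Denoting it by $\tau$, we have
\begin{equation}\label{factor}
c(s,t)=\tau^{-1}g,\qquad d\tau=-\omega\tau,
\end{equation}
where $g$ and $\omega$ are bounded and $\tau$ has integral exponents.

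The next lemma is the form of Griffiths transversality that we need.

\begin{lemma}\label{transv}
The slopes of $\n_F/[\n_F,\n_F]$ lie in $[-1,0)$.
\end{lemma}

\begin{proof}
Let $\mathfrak q$ be a stable complement of $\n_F$ in $\n$. The map $\mathfrak q\times N_F\to N$, $(x,h)\mapsto\exp(x)h$, is triangular for the slope grading, so it is an isomorphism of varieties. The elements $\tau$ and $g=\tau c(s,t)$ have the same component in $\mathfrak q$. This component is therefore bounded with integral exponents, so it is defined over $W(\Omega)[[\e]][1/p]$. After a change of frame, we may assume that $\tau$ and $g$ lie in $N_F$. Then $\omega$ takes values in $\n_F$.

Let $\pi\colon N_F\to D$ be an abelian quotient, compatible with $\ph$, with $D$ isoclinic of slope $-\lambda<-1$. Write
\[
\pi(c(s,t))=\pi(g)-\pi(\tau)=\sum w_\alpha[\e]^\alpha .
\]
Both $\pi(g)$ and $d\pi(\tau)=-\pi(\omega)$ are bounded. So $|w_{p^n\alpha}|=O(p^n)$ for each fixed $\alpha$. On the other hand $w_{p^n\alpha}=\ph^n(w_\alpha)$, whose norm is comparable to $p^{\lambda n}|w_\alpha|$. Hence all $w_\alpha$ vanish. By minimality of $N_F$ we get $D=0$.
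\end{proof}

By a \emph{representation} of $N$ we mean an algebraic representation on a $\ph$-module, compatible with $\ph$.

\begin{lemma}\label{horizontal}
Let $V$ be a representation of $N$, and $\kappa=\kappa(F)$. Then
\[
\{w\in V\otimes K_\Omega:\ c(s,t)\,t(w)=s(w)\text{ in }V\otimes B_F\}=V^{N_F}\otimes K_\kappa .
\]
\end{lemma}

\begin{proof}
The left-hand side $Z$ is a $\ph$-stable $K_\kappa$-vector space. Looking at Witt components, we see that $K_\kappa$ is the set of elements of $K_\Omega$ on which $s=t$.

Suppose that $w_1+\sum_{i>1}a_iw_i=0$ is a shortest $K_\Omega$-linear relation between $K_\kappa$-independent elements of $Z$. Apply $s$ and $c(s,t)\circ t$, and subtract. We get $\sum_{i>1}(s(a_i)-t(a_i))s(w_i)=0$. The $w_i$ with $i>1$ are $K_\Omega$-independent, so $a_i\in K_\kappa$, a contradiction.

Thus $Z\otimes_{K_\kappa}K_\Omega$ embeds in $V\otimes K_\Omega$. By Dieudonn\'e--Manin, $Z=V_0\otimes K_\kappa$ for a stable subspace $V_0\subset V$. This is the space of vectors of $V$ fixed by $c(s,t)$, which is $V^{N_F}$ by minimality of $N_F$.
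\end{proof}

\subsection{Kernels of additive cocycles}
Let $D$ be a $\ph$-module with slopes in $[-1,0)$. An \emph{additive cocycle} on $F$ assigns, functorially in $R$, an element $\xi(a,b)\in\widetilde D(R)$ to each $F$-close pair, so that $\xi(a,b)+\xi(b,b')=\xi(a,b')$. We first prove a constant rank theorem for such cocycles.

\begin{proposition}\label{kernel}
Let $\xi$ be an additive cocycle on $F$. There is a field $F\subset F'\subset\Omega$ such that:
\begin{itemize}
\item[$(i)$] $a\sim_{F'}b$ if and only if $a\sim_Fb$ and $\xi(a,b)=0$;
\item[$(ii)$] $e(F)-e(F')\leqslant\delta(D)$;
\item[$(iii)$] for $a\colon\Omega\to R$, the set $Y_a=\{\xi(a,b):b\sim_Fa\}\subset\widetilde D(R)$ depends only on the restriction of $a$ to $\kappa(F')$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $P=P_F$, $\delta=\delta(D)$ and $T=\Omega[[x_1^{1/p^\infty},\dots,x_\delta^{1/p^\infty}]]$. The coordinates of $\xi(s,t)$ define a continuous $\Omega$-algebra map $\theta\colon T\to P$. Let $C$ be the image of $T$ in $P/(\e)=\Omega\otimes_F\Omega$. It is generated over $\Omega\otimes1$ by the images of the $p$-power roots of these coordinates.

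\emph{Step 1: the field $F'$.} Let $s_1,s_2,s_3$ be the universal triple of $F$-close maps. Then $\xi(s_1,s_3)=\xi(s_1,s_2)+\xi(s_2,s_3)$. The group law of $\widetilde D$ is given by series over $k$, and all coordinates become nilpotent in $\Omega\otimes_F\Omega\otimes_F\Omega$. In this ring, the roots of the coordinates of $\xi(s_1,s_3)$ are therefore polynomials over $\Omega\otimes\Omega\otimes1$ in the roots of the coordinates of $\xi(s_2,s_3)$. The converse holds by symmetry. So the two base changes of $C$ along $\Omega\rightrightarrows\Omega\otimes_F\Omega$ coincide. By faithfully flat descent,
\[
C=\Omega\otimes_FF'
\]
for an $F$-subalgebra $F'\subset\Omega$, which is a field.

\emph{Step 2: proof of $(i)$.} Let $J\subset P$ be the ideal generated by all the $\theta(x_j)^{1/p^m}$. The images of these elements generate the kernel of the multiplication map $C\to\Omega$. Hence $P/(J+(\e))=\Omega\otimes_{F'}\Omega$. The Frobenius automorphism of $P$ preserves $J$, so $P/(J+(\e^{p^n}))=\Omega\otimes_{F'^{p^n}}\Omega$ for all $n$. Thus $P_{F'}$ is the quotient of $P$ by the closure of $J$. This is $(i)$.

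\emph{Step 3: a transversal slice.} The ring $C$ is a quotient of a perfect ring, so its Frobenius is surjective. This means that $F'=F\cdot F'^p$. After renumbering, $z_{\rho+1},\dots,z_e$ is therefore a $p$-basis of $F'$, where $\rho=e(F)-e(F')$. The field $\Omega$ is obtained from $F'$ by freely adjoining the $p$-power roots of this basis. Consequently
\[
P/(\e)=C[\e_{\rho+1}^{1/p^\infty},\dots,\e_e^{1/p^\infty}]/(\e_{\rho+1},\dots,\e_e).
\]
Let $\overline P=\Omega[[\e_1^{1/p^\infty},\dots,\e_\rho^{1/p^\infty}]]$, regarded as a quotient of $P$, and let $\overline\theta\colon T\to\overline P$ be the induced map. The last display shows that $C\to\overline P/(\e)$ is bijective. So, modulo $(\e)$, the maps $\theta$ and $\overline\theta$ have the same kernel and $\overline\theta$ is surjective. Applying Frobenius, the same holds modulo each $(\e^{p^n})$. In particular $\theta$ and $\overline\theta$ have the same kernel $\mathfrak a$.

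By surjectivity modulo $(\e)$, for large $m$ we have in $\overline P$
\begin{equation}\label{nak}
(\e^{1/p})\subset\big(\overline\theta(x_1)^{1/p^m},\dots,\overline\theta(x_\delta)^{1/p^m}\big)+(\e).
\end{equation}
Nakayama's lemma removes the term $(\e)$. So the $\overline\theta(x_j)$ generate an ideal of definition. By completeness $\overline\theta$ is surjective, and $T/\mathfrak a\cong\overline P$ as topological rings.

Modulo $(\e)$, the inclusion \eqref{nak} involves finitely many polynomials in the $\e_i^{1/p^n}$, for some $n$. Apply Nakayama's lemma to them in the regular local ring $\Omega[[\e_1^{1/p^n},\dots,\e_\rho^{1/p^n}]]$. We obtain $\delta$ elements generating an ideal primary to the maximal ideal. Hence $\rho\leqslant\delta$, which is $(ii)$.

\emph{Step 4: proof of $(iii)$.} To give $b\sim_Fa$ is to give a continuous map $P\to R$ extending $a$. By Step~3, $\theta$ factors through $T/\mathfrak a$, and $T/\mathfrak a\to P$ has a continuous retraction. So $Y_a$ is the set of all continuous maps $T/\mathfrak a\to R$ extending $a$.

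If $a\sim_{F'}a'$, then $Y_a=Y_{a'}$ by $(i)$ and additivity. Apply this over all test rings over $P_{F'}$. The two completed base changes of $T/\mathfrak a\cong\overline P$ along $\Omega\rightrightarrows P_{F'}$ are test rings, and they represent the same subfunctor of $\widetilde D$. So they are the same quotient of $P_{F'}[[x^{1/p^\infty}]]$. Let $\mathfrak a_m$ be the image of $\mathfrak a$ in
\[
T/(x^{p^m})=\Omega\otimes_kk[x^{1/p^\infty}]/(x^{p^m}).
\]
We have just seen that its two base changes to $\Omega\otimes_{F'^{p^n}}\Omega$ agree. By descent, the subspace $\mathfrak a_m$ is defined over $F'^{p^n}$ for every $n$. Its smallest field of definition therefore lies in $\kappa(F')$. Finally, a point with coordinates $y$ lies in $Y_a$ if and only if, for every $m$, the equations $\mathfrak a_m$, transported by $a$, vanish at $y$ modulo $(y^{p^m})$. This proves $(iii)$.
\end{proof}

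If no new constants appear, then passing to the kernel of an additive cocycle can only remove an abelian part of the monodromy.

\begin{proposition}\label{derived}
In Proposition~\ref{kernel}, assume that $\kappa(F')=\kappa(F)$. Then $[\n_F,\n_F]\subset\n_{F'}$.
\end{proposition}

\begin{proof}
Put $\kappa=\kappa(F)$. Choose a representation $V$ of $N$ such that $N_{F'}$ is the pointwise stabilizer of $V'=V^{N_{F'}}$. For example, let $N$ act by right translation on the part of $\cO(N)$ of slope at most $m$, with $m$ so large that this part contains coordinates on the affine space $N/N_{F'}$. By Proposition~\ref{kernel}$(i)$,
\begin{equation}\label{same}
\xi(a,b)=\xi(a,b')\quad\Longrightarrow\quad c(a,b)v=c(a,b')v\quad\text{for all }v\in V'.
\end{equation}

We claim that $c(s,t)$ preserves $V'\otimes B_F$, and that the following holds.
\begin{itemize}
\item[$(*)$] Let $a'\sim_Fb'$ and let $a_0\colon\Omega\to R$ agree with $a'$ on $\kappa$. Then there is $b_0\sim_Fa_0$ such that $\xi(a_0,b_0)=\xi(a',b')$, and $c(a_0,b_0)=c(a',b')$ on $V'$.
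\end{itemize}
We work in the universal case. Let $R_1=\Omega\,\widehat\otimes_\kappa P_F$, and let $a\colon\Omega\to R_1$ be the inclusion of the first factor. It agrees with $s$ on $\kappa=\kappa(F')$. By Proposition~\ref{kernel}$(iii)$, there is $b\sim_Fa$ with $\xi(a,b)=\xi(s,t)$. We have $B^+_\cris(R_1/(\e))=K_\Omega\widehat\otimes_{K_\kappa}B_F$. Choose an orthonormal basis $(f_i)$ of the $K_\kappa$-Banach space $B_F$. For $v\in V'$, write
\[
c(a,b)v=\sum_iw_i\otimes f_i,\qquad w_i\in V\otimes K_\Omega .
\]
Let $(s',t')$ be the universal $F'$-close pair. It gives two maps from $R_1$ to $R_2=P_{F'}\widehat\otimes_\kappa P_F$, which send $(a,b)$ to pairs $(s',b_1)$ and $(t',b_2)$. Both pairs have $\xi$ equal to $\xi(s,t)$, and $\xi(s',t')=0$. So $\xi(s',b_1)=\xi(s',b_2)$, and \eqref{same} gives
\[
c(s',b_1)v=c(s',b_2)v=c(s',t')\,c(t',b_2)v
\]
in $V\otimes B_{F'}\widehat\otimes_{K_\kappa}B_F$. Comparing the coefficients of $f_i$ gives $s'(w_i)=c(s',t')t'(w_i)$. By Lemma~\ref{horizontal}, $w_i\in V'\otimes K_\kappa$. Thus $c(a,b)v$ lies in $V'\otimes B_F$. Apply the retraction $R_1\to P_F$ which sends $a$ to $s$, and use \eqref{same} again. We find $c(a,b)v=c(s,t)v$. The claim follows by applying the map $R_1\to R$ defined by $a_0$ and $(a',b')$.

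Now let $t_1,t_2$ be two copies of $t$ in independent sets of variables, with values in $P_F\widehat\otimes_\Omega P_F$. Apply $(*)$ to the pair $(s,t_2)$ with $a_0=t_1$, and to the pair $(s,t_1)$ with $a_0=t_2$. Call the resulting maps $u_1$ and $u_2$. Then $\xi(s,u_1)=\xi(s,t_1)+\xi(s,t_2)=\xi(s,u_2)$. On $V'$ we therefore have
\[
c(s,t_1)c(s,t_2)=c(s,u_1)=c(s,u_2)=c(s,t_2)c(s,t_1).
\]
Write $c(s,t)|_{V'}=\sum c_\alpha[\e]^\alpha$ with $c_\alpha\in\End(V')\otimes K_\Omega$. The last identity says that the $c_\alpha$ commute with each other. As $\ph(c_\alpha)=c_{p\alpha}$, the algebra which they generate is stable. By Dieudonn\'e--Manin it comes from a stable commutative subalgebra $A\subset\End(V')$.

The elements of $N$ which preserve $V'$ and act on it through $A$ form a stable subgroup. This subgroup contains $c(s,t)$, hence $N_F$. So $[N_F,N_F]$ fixes $V'$ pointwise, and lies in $N_{F'}$.
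\end{proof}

\subsection{First integrals in higher level}

\begin{proposition}\label{local}
Let $\h\subset\n$ be a stable subalgebra which does not contain $\g_{<-1}$. There is an algebraically closed field $k\subset\kappa\subset\Omega$ such that
\[
\trdeg_k\kappa\leqslant\delta(\n/\h)\qquad\text{and}\qquad\n_{L\kappa}\neq\n .
\]
\end{proposition}

\begin{proof}
Let $-\lambda_1>\dots>-\lambda_m$ be the slopes of $\n$. Put $\h_0=\n$ and $\h_i=\h+\g_{<-\lambda_i}$, so that $\h_m=\h$. Then $[\h_{i-1},\h_{i-1}]\subset\h_i$, and $D_i=\h_{i-1}/\h_i$ is the part of slope $-\lambda_i$ of $\n/\h$.

Starting from any field $L\subset F_0\subset\Omega$, we construct $F_0\subset\dots\subset F_m$ such that
\[
a\sim_{F_i}b\quad\Longleftrightarrow\quad a\sim_{F_0}b\ \text{ and }\ c(a,b)\in\widetilde H_i(R).
\]
Given $F_{i-1}$, compose $c$ with $H_{i-1}\to D_i$. If $\lambda_i\leqslant1$, this is an additive cocycle on $F_{i-1}$, and Proposition~\ref{kernel} provides $F_i$. If $\lambda_i>1$, it vanishes by Lemma~\ref{transv}, and we take $F_i=F_{i-1}$.

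Do this first with $F_0=L$, and put $\kappa=\kappa(F_m)$. By \eqref{trdeg} and Proposition~\ref{kernel}$(ii)$,
\[
\trdeg_k\kappa\leqslant\sum_{\lambda_i\leqslant1}\delta(D_i)=\delta(\n/\h).
\]

Do it again starting from $F_0'=L\kappa$. As $L\subset L\kappa\subset F_m$, the relations $\sim_{F'_m}$ and $\sim_{F_m}$ coincide. So $\kappa(F'_m)=\kappa$, and all the $F'_i$ have field of constants $\kappa$. Suppose that $\n_{F'_{i-1}}$ contains $\g_{<-1}$. By Lemma~\ref{transv}, so does its derived algebra. By Proposition~\ref{derived}, so does $\n_{F'_i}$. But $\n_{F'_m}\subset\h$ does not contain $\g_{<-1}$. Hence $\n_{L\kappa}$ does not contain it either.
\end{proof}

\section{Monodromy of fibrations and period dimension}

\subsection{Results on monodromy groups}
We use three known results. The monodromy group of a lisse sheaf always means the geometric one.

\begin{itemize}
\item[(M1)] Let $\cE$ be a global $F$-isocrystal on $S$ which is pure, with algebraic Frobenius eigenvalues. This holds if its constituents over $\overline{\Q}_p$ have determinants of finite order. Then $\cE$ has an $\ell$-adic companion \cite{AE,KeI}. After pull-back to any smooth irreducible variety, the neutral components of the two monodromy groups are semisimple. Together with their tautological representations, they come from one group with one representation over a number field \cite{DA20}.
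\item[(M2)] Given a lisse sheaf and a fibration, the monodromy group on a general closed fibre is conjugate to the monodromy group on the geometric generic fibre (Pink, see \cite[Thm.~8.18.2]{Ka90}).
\item[(M3)] Let $\cE$ be a semisimple overconvergent $F$-isocrystal with constant Newton polygon on a smooth irreducible variety $Z$, and let $x\in Z(k)$. In the monodromy group of $\cE$, consider the stabilizer of the slope filtration at $x$. Its unipotent radical is the monodromy group of the restriction of $\cE$ to $\Spec\widehat\cO_{Z,x}$. This combines \cite[Thm.~1.1.1]{DA23} with the local monodromy theorem of \cite[\S1.3]{DvH}.
\end{itemize}

\begin{remark}\label{pullback}
Suppose that a lisse sheaf has finite monodromy on the closed fibres of a fibration $S'\to B$. By (M2), it has finite monodromy on the geometric generic fibre $S'_{\bar\eta}$. Replace $S'$ by a finite \'etale cover on which the image of the fundamental group is torsion-free. Then shrink, and replace $B$ by an \'etale cover to keep the fibres connected. The sheaf is now constant on $S'_{\bar\eta}$. By the exact sequence $\pi_1(S'_{\bar\eta})\to\pi_1(S')\to\pi_1(B)\to1$, it comes from $B$.
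\end{remark}

\begin{lemma}\label{dichotomy}
Let $U\leftarrow S'\to B$ be a fibration. After shrinking $B$, either $\cM$ has finite monodromy on every closed fibre, or its monodromy Lie algebra on every closed fibre is $\g$.
\end{lemma}

\begin{proof}
The arithmetic monodromy group of $\cG$ consists of automorphisms of the semisimple Lie algebra $\g$, and it contains the inner ones. So its characters have finite order, and (M1) applies to $\cG$. The neutral monodromy group of the companion is therefore an adjoint group acting on its Lie algebra.

The image of $\pi_1(S'_{\bar\eta})$ is normal in $\pi_1(S')$, whose image is open in $\pi_1(S)$. By (M2), the neutral monodromy group of the companion on a general closed fibre is a product of simple factors of this adjoint group, of dimension independent of the fibre. Its dimension and that of its space of invariants add up to $\dim\g$.

By (M1), the monodromy Lie algebra $\g'\subset\g$ of $\cM$ on such a fibre is semisimple and has the same two properties. So $\g$ is the direct sum of $\g'$ and its centralizer, and $\g'$ is an ideal. It is stable, hence equal to $0$ or $\g$.
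\end{proof}

\subsection{Period dimensions in higher level}

\begin{proposition}\label{global}
Let $k\subset\kappa\subset\Omega$ be algebraically closed. If $\n_{L\kappa}\neq\n$, then $\pd(\cM)\leqslant\trdeg_k\kappa$.
\end{proposition}

\begin{proof}
The kernel of $\cO(U)\otimes_k\kappa\to\Omega$ is a prime ideal. It is defined over a finitely generated extension $\kappa_0\subset\kappa$ of $k$, which we take with algebraic closure $\kappa$. Then $k(S)\kappa_0$ is finite over $k(S)$ and regular over $\kappa_0$. Models of these two fields give a fibration $U\leftarrow S'\to B$ with $\dim B=\trdeg_k\kappa$. We may assume that $S'$ is affine with \'etale coordinates $(u,z)$, where $u$ is a system of \'etale coordinates on $B$. The field $F=L\kappa$ is the separable closure of $k(S)\kappa$, and $z$ is a $p$-basis of $F$.

Let $\widetilde S'$ be the universal pro-finite-\'etale cover of $S'$, with $\cO(\widetilde U)\subset\cO(\widetilde S')\subset F$. Let $A$ be the $p$-adically complete lift of $\cO(\widetilde S')$ which is formally \'etale over $W(k)[u,z]$. Choose a frame of $\cG$ over $A$, with connection form $\omega$. As $\n$ is nilpotent, $\n'=\n_F+[\n,\n]$ is different from $\n$. Let $\pi\colon N\to D=\n/\n'$ be the quotient. The form $\pi(\omega)$ is closed. The Taylor series in the variables $z$ of a primitive of $\pi(\omega)$ is
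\[
\sum_{\alpha\neq0}\eta_\alpha\e^\alpha,\qquad\eta_\alpha\in D\otimes A[1/p].
\]

Choose $\iota\colon A\to W(\Omega)$ lifting the inclusion in $\Omega$. It is injective modulo $p$, hence isometric. The map $t$ fixes $u$ and sends $z$ to $z+\e$. So the Taylor map $A\to W(\Omega)[[\e]]$ at $\iota$ in the variables $z$ lifts $t$, and we may use the pull-back of our frame in \eqref{factor}. Up to its constant term, $\pi(\tau)$ is then $-\sum\iota(\eta_\alpha)\e^\alpha$. Since $\pi(c(s,t))=0$, we have $\pi(\tau)=\pi(g)$, which is bounded. Hence the $\eta_\alpha$ are bounded in $D\otimes A[1/p]$.

Let $Z$ be a closed fibre of $S'\to B$ and $x\in Z(k)$. Evaluate the $\eta_\alpha$ at a $W(k)$-point of $A$ above $x$. We obtain a primitive $f\in D\otimes W(k)[[\e]][1/p]$ of $\pi(\omega)$ on the formal neighbourhood of $x$ in $Z$. Changing the frame by the exponential of a lift of $-f$ makes the connection form $\n'$-valued. So the monodromy group of $\cG$ on $\Spec\widehat\cO_{Z,x}$ has dimension less than $\dim\n$.

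Suppose that the monodromy Lie algebra on $Z$ were $\g$. Then $\cG|_Z$ would be irreducible, because its subobjects would give stable ideals of $\g$. By (M3), its monodromy group on $\Spec\widehat\cO_{Z,x}$ would be $N$. This is a contradiction. By Lemma~\ref{dichotomy}, $\cM$ has finite monodromy on all closed fibres once $B$ is shrunk. Hence $\pd(\cM)\leqslant\dim B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\h\subset\n$ be a stable subalgebra not containing $\g_{<-1}$. Apply Proposition~\ref{global} to the field $\kappa$ of Proposition~\ref{local}. This gives $\pd(\cM)\leqslant\delta(\n/\h)$.
\end{proof}

\section{The Newton bound for classical groups and $\ell$-adic sheaves}

\subsection{Classical groups}

\begin{proof}[Proof of Theorem~\ref{classical}]
$(a)$ Let $V=\cM_x$ with $x$ general. Choose a simple $\ph$-submodule $A\subset V_b$. It has dimension $n$. The subalgebra
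\[
\h=\{X\in\n:\ XA=0\}
\]
is stable, and $\n/\h$ embeds in $\Hom(A,V_{<b})$. Therefore
\[
\delta(\n/\h)\leqslant n\sum_{b-1\leqslant a<b}(b-a)m_a .
\]
By Theorem~\ref{main}, it suffices to show that $\h$ does not contain $\g_{<-1}$; this also shows that the level is greater than $1$.

Take $0\ne v\in A$. The slope grading gives $\g_{<-1}v=\g v\cap V_{<b-1}$. In the linear and symplectic cases $\g v=V$, so this space is non-zero. In the orthogonal case $\g v=v^\perp$, which meets $V_{<b-1}$ non-trivially if $\dim V_{<b-1}\geqslant2$. There remains the case where $b$ is not the largest slope. Frobenius normalizes $\g$, so it is a similitude of the quadratic form. Hence $v$ is orthogonal to the part of $V$ of smallest slope, which lies in $V_{<b-1}$.

$(b)$ As $\cM$ is irreducible, all of $m_0,\dots,m_w$ are non-zero by \cite{DK}. For $0<i<w$, apply $(a)$ with $b=i+1$ and $n=1$. The extra hypothesis in the orthogonal case is $m_0+\dots+m_{w-2}\geqslant2$. It fails only in the K3 type.
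\end{proof}

\subsection{Lisse sheaves}

\begin{proof}[Proof of Corollary~\ref{ladic}]
The sheaf $\ad\cL$ is irreducible. Its determinant has finite order because it is a sheaf of simple Lie algebras. By the results collected and completed in \cite[Thm.~0.1.1]{KeII}, its Frobenius eigenvalues are algebraic and are units away from $p$, the field $E$ is a number field, and there is a crystalline companion at each place of $E$ above $p$.

Suppose that $(i)$ fails. Then, for some place $v$ above $p$, the companion $\cE$ has a slope less than $-1$ at a closed point. By semicontinuity of the Newton polygon, it has a generic slope less than $-1$. By independence of $\ell$ \cite{DA20}, the neutral monodromy group of $\cE$ is simple and acts by its adjoint representation. It is also the neutral component of the arithmetic monodromy group, since $\det\cE$ has finite order. So the Lie algebra object $\cE'\subset\End(\cE)$ is isomorphic to $\cE$ on a finite \'etale cover.

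The object $\cE$ is isomorphic to its conjugates under $\operatorname{Gal}(\overline{\Q}_p/E_v)$, by isomorphisms unique up to scalars. Hence $\End(\cE)$ and $\cE'$ descend to $E_v$. Forgetting the action of $E_v$ on the descent of $\cE'$ gives a global $F$-isocrystal $\cM$. Over $\overline{\Q}_p$, it is the sum of the $[E_v:\Q_p]$ conjugates of $\cE'$. Its monodromy Lie algebra $\g$ becomes a subdirect product of theirs. It is therefore a product of simple factors, permuted transitively by $\operatorname{Gal}(\overline{\Q}_p/\Q_p)$.

A stable ideal of $\g$ extends to a sub-$F$-isocrystal of $\cG$ on a finite \'etale cover with connected monodromy, so it gives a Galois-invariant set of factors. Thus $\cM$ has simple monodromy. Its level is greater than $1$, because $\cE'$ is a quotient of $\cG$ over $\overline{\Q}_p$. By Theorem~\ref{main},
\[
\pd(\cM)\leqslant\tfrac12\dim\g\leqslant\tfrac12[E_v:\Q_p]\operatorname{rank}(\ad\cL).
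\]
Wherever $\cM$ has finite monodromy, so do $\cE$, $\ad\cL$ and $\cL$. Remark~\ref{pullback} now gives $(ii)$.
\end{proof}

\section{Maximality of the universal family of Calabi--Yau hypersurfaces}

Let $p$ be odd and $n\geqslant3$. The $\ell$-adic monodromy group of the primitive cohomology over $U_n$ is the full symplectic or orthogonal group \cite[\S4.4]{De}, \cite[Thm.~11.4.9]{KS}. By (M1), the Lie algebra $\g_{(n)}$ is symplectic or orthogonal too. The general hypersurface is ordinary \cite{Il}, so the generic slopes are $0,\dots,n$ and $m_{n-1}=h^{n-1,1}$. Theorem~\ref{main} and the proof of Theorem~\ref{classical}$(a)$, with $b=n$, give
\[
\pd(\cM_n)\leqslant\mN(\g_{(n)})\leqslant h^{n-1,1}.
\]
The same upper bound holds for any global $F$-isocrystal with this group and these slopes. So Proposition~\ref{sharp} follows from the next statement.

\begin{proposition}
We have $\pd(\cM_n)\geqslant h^{n-1,1}$.
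\end{proposition}

\begin{proof}
Consider a fibration $U_n\leftarrow S'\to B$ with finite monodromy on its closed fibres. The image of a general fibre contains a dense smooth subvariety $Z$, of codimension $\dim B$ in $U_n$, which lies in the ordinary locus. The $\ell$-adic monodromy on $Z$ is finite, so that of $\cM_n$ is finite by (M1). Fix $x\in Z(k)$, corresponding to a hypersurface $X$. The Euler sequence gives $H^1(X,T_{\mathbb P^{n+1}}|_X)=0$, so the Kodaira--Spencer map $T_xU_n\to H^1(X,T_X)$ is surjective. Its target has dimension $h^{n-1,1}$, because the canonical bundle of $X$ is trivial. It remains to show that this map kills $T_xZ$.

Let $\Spec k[[z]]\to Z$ be an arc through $x$. The monodromy group of $\cM_n$ on the arc is finite. It is also unipotent, since the graded pieces of the slope filtration are constant there. So it is trivial. Let $H$ be the middle crystalline cohomology over $W(k)[[z]]$. It is a free module, and $H/pH$ is the de Rham cohomology. The horizontal sections of $H[1/p]$ form a $\ph$-module in which the slope $n$ occurs. Hence there is a horizontal $v\in H\setminus pH$ with $\ph(v)=p^nv$.

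Apply Mazur's theorem \cite[Thm.~8.26]{BO} over the perfection of $k((z))$. It shows that the reduction of $v$ lies in the line bundle $\Fil^n\subset H/pH$. So the linear map $\Fil^n\to(H/pH)/\Fil^n$ induced by the Gauss--Manin connection kills a non-zero section, and therefore vanishes. This map is the cup product with the Kodaira--Spencer class of the arc \cite[Prop.~1.4.1.7]{Ka72}. Contraction with a generator of $H^0(X,\Omega^n_X)$ is an isomorphism $H^1(X,T_X)\cong H^1(X,\Omega_X^{n-1})$. Thus the Kodaira--Spencer class vanishes at $x$.
\end{proof}

\begin{thebibliography}{BCFN}

\bibitem[AE]{AE} T.~Abe and H.~Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[Amb]{Amb} E.~Ambrosi, \emph{Specialization of N\'eron--Severi groups in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

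\bibitem[Ax]{Ax} J.~Ax, \emph{Some topics in differential algebraic geometry I}, Amer. J. Math. 94 (1972).

\bibitem[BKU]{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[BO]{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[CKT]{CKT} J.~Carlson, A.~Kasparian and D.~Toledo, \emph{Variations of Hodge structure of maximal dimension}, Duke Math. J. 58 (1989).

\bibitem[CS]{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem[Cr]{Cr} R.~Crew, \emph{$F$-isocrystals and $p$-adic representations}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46 (1987).

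\bibitem[DA20]{DA20} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).

\bibitem[DA23]{DA23} M.~D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).

\bibitem[DvH]{DvH} M.~D'Addezio and P.~van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{A stacky approach to crystals}, arXiv:1810.11853.

\bibitem[DK]{DK} V.~Drinfeld and K.~Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. 13 (2017).

\bibitem[Il]{Il} L.~Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Ka72]{Ka72} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).

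\bibitem[Ka90]{Ka90} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.

\bibitem[KM]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[KS]{KS} N.~Katz and P.~Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloq. Publ. 45, 1999.

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Notes on isocrystals}, J. Number Theory 237 (2022).

\bibitem[KeI]{KeI} K.~Kedlaya, \emph{\'Etale and crystalline companions, I}, arXiv:1811.00204.

\bibitem[KeII]{KeII} K.~Kedlaya, \emph{\'Etale and crystalline companions, II}, arXiv:2008.13053.

\bibitem[Kh]{Kh} N.~Khelifa, \emph{Global variations of Hodge structures of maximal dimension}, arXiv preprint, December 2024.

\bibitem[Ko]{Ko} P.~Kowalski, \emph{Ax--Schanuel condition in arbitrary characteristic}, J. Inst. Math. Jussieu 18 (2019).

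\bibitem[KrM]{KrM} J.~Kramer-Miller, \emph{Log-decay $F$-isocrystals on higher dimensional varieties}, arXiv:1902.04730.

\bibitem[KP]{KP} R.~Krishnamoorthy and A.~P\'al, \emph{Rank $2$ local systems and abelian varieties}, Selecta Math. 27 (2021).

\bibitem[SW]{SW} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\end{thebibliography}
\end{document}
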